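\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\mass}[1]{[\![#1]\!]}

\title{The Erd\H{o}s--R\'enyi scaling limit for percolation\\
on finite transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
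Borgs, Chayes, van der Hofstad, Slade and Spencer showed that, on a transitive
graph with $V$ vertices obeying their triangle condition, the largest critical
percolation clusters have size of order $V^{2/3}$. We determine the law of these
sizes. If the triangle condition holds and the relaxation time of simple random
walk is $o(V^{1/3})$, then throughout the scaling window the rescaled cluster
sizes converge to Aldous's standard multiplicative coalescent, as they do on the
complete graph. Nothing else is assumed about the graph or its symmetry group,
and the degree need not tend to infinity. The theorem becomes false if
$o(V^{1/3})$ is replaced by $O(V^{1/3})$.

The proof has two parts. We first use the lace expansion, with trace
inequalities in place of Fourier analysis, to show that the triangle condition
implies an infrared bound on every finite transitive graph. We then deduce from
this bound that large clusters merge at rates proportional to the products of
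their sizes.
\end{abstract}

\noindent{\bf Subject classifications}: 05C80, 60K35, 82B43

\smallskip\noindent{\bf Keywords}: random graph, scaling window, triangle
condition, lace expansion, multiplicative coalescent

\section{Introduction and results}

\subsection{Introduction}

Inside its scaling window, the random graph on $V$ vertices has clusters of size
$V^{2/3}$, and Aldous \cite{Ald} found their joint limit law. The same
behaviour is expected on finite graphs that are sufficiently high-dimensional.
Borgs, Chayes, van der Hofstad, Slade and Spencer \cite{I,II} proposed a
triangle condition as the meaning of ``high-dimensional.'' They proved that it
gives the random graph orders of magnitude below and inside the window, and they
verified it for a large class of tori.

The limit law has since been established for particular graphs, notably the
hypercube \cite{BBN} and the high-dimensional torus \cite{BN}, by arguments that
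use detailed information about the graph. The purpose of this paper is to prove
it in the generality of \cite{I}. The triangle condition does not suffice by
itself, since it cannot distinguish one random graph from two weakly joined
copies. We show that the only missing hypothesis is a lower bound on the
spectral gap, and that the gap has to be compared with the width of the window.

\subsection{The triangle condition on finite graphs}

Let $\G$ be a finite connected transitive graph with $V$ vertices of degree
$\Omega$, and let $0$ be a fixed vertex. Let $D$ be the transition matrix of
simple random walk, with eigenvalues $1=\nu_1>\nu_2\ge\dots\ge\nu_V$. The
\emph{spectral gap} is $\gamma=1-\nu_2$.

Each bond is occupied with probability $p$, independently, and we use the
standard monotone coupling of the different values of $p$. We write $C(x)$ for
the cluster of $x$, and $C_1(p),C_2(p),\dots$ for the clusters in decreasing
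order of size. The two-point function $\tau_p(x,y)=\Pb_p(x\conn y)$ is regarded
as a matrix $T=T_p$, and the susceptibility is $\chi(p)=\E_p|C(0)|$. Following
\cite{I}, we fix $\lambda>0$ and define $p_c$ by
\begin{equation}
\chi(p_c)=\lambda V^{1/3}.
\end{equation}
The \emph{triangle condition} is the statement that
\begin{equation}\label{tc}
T_p^3(x,y)\le\delta_{x,y}+a_0\qquad\text{for all }x,y
\end{equation}
at $p=p_c$, and hence at all $p\le p_c$, with $a_0$ a small constant. It is a
finite-graph version of the condition of Aizenman and Newman \cite{AN}.

\subsection{The multiplicative coalescent}

Let $\ell^2_\downarrow$ be the set of nonincreasing nonnegative sequences with
finite $\ell^2$ norm. For a vector $y$ we write $\|y\|_k$ for its $\ell^k$ norm
and $\|y\|=\|y\|_2$. In the multiplicative coalescent, blocks of masses $y_i$
and $y_j$ merge at rate $y_iy_j$. The \emph{standard} multiplicative coalescent
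$(Z(s))_{s\in\R}$ is the version in which $Z(s)\in\ell^2_\downarrow$ has the law
of the ordered lengths of the excursions of $W(u)+su-u^2/2$ above its running
minimum, where $W$ is a Brownian motion \cite{Ald}. We use three known facts.

\begin{itemize}
\item[(M1)] \cite[Propositions 4 and 5]{Ald}. Suppose that finite vectors
$y=y^{(n)}$ and times $q_n$ obey
\[
\|y\|_3^3/\|y\|^6\to1,\qquad \|y\|_\infty/\|y\|^2\to0,\qquad q_n-\|y\|^{-2}\to s .
\]
Then the coalescent started from $y$ and run for time $q_n$ converges in law to
$Z(s)$. The coalescent is Feller on $\ell^2_\downarrow$, so the convergence
holds jointly for finitely many such sequences of times.
\item[(M2)] \cite[Lemma 17]{Ald}. If $y$ lists the component masses of a
vertex-weighted graph, and $y'$ those of a subgraph, both in decreasing order,
then $\|y-y'\|^2\le\|y\|^2-\|y'\|^2$.
\item[(M3)] \cite[Theorem 4]{AL}. As $s\to-\infty$, $s+\|Z(s)\|^{-2}\to0$ in
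probability.
\end{itemize}
It is also clear from the Brownian description that $Z_1(s)/s\to2$ and
$Z_2(s)/s\to0$ in probability as $s\to\infty$.

\subsection{Main results}

\subsubsection{The scaling limit}

We consider sequences $\G_n$ of finite connected transitive graphs with
$V\to\infty$, and usually omit the index $n$.

\begin{theorem}[The scaling limit]\label{main}
There are absolute constants $a_1,C>0$ for which the following holds. Suppose
that every $\G_n$ obeys the triangle condition, with fixed $\lambda>0$ and fixed
$a_0\in(0,a_1]$, and that
\begin{equation}\label{gap}
\gamma V^{1/3}\to\infty .
\end{equation}
Then there are deterministic $p^*_n=p_c+O(\Omega^{-1}V^{-1/3})$ and
$\xi_n,\zeta_n\in[1-Ca_0,1+Ca_0]$ such that, with
$p(s)=p_n^*+\zeta_ns\,\Omega^{-1}V^{-1/3}$,
\begin{equation}\label{limit}
\big(\xi_nV^{-2/3}|C_j(p(s))|\big)_{j\ge1}\ \Rightarrow\ Z(s)
\qquad\text{in }\ell^2_\downarrow,
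\end{equation}
jointly for any finite set of values $s\in\R$. In addition,
$\xi_n^2V^{-1/3}\chi(p(s))\to\E\|Z(s)\|^2$. Both statements remain true if $s$
is replaced on the left by a sequence converging to $s$.
\end{theorem}

The triangle condition can be replaced by a hypothesis about random walks. Let
\[
\beta(\G)=\frac1V\sum_{i=2}^V\frac{\nu_i^2}{(1-\nu_i)^3}.
\]
On a torus, this is the random walk triangle of \cite[Assumption 1.1]{II}.

\begin{cor}\label{rw}
There is an absolute constant $\beta_0>0$ such that the conclusions of
Theorem~\ref{main} hold, for suitable $\lambda$ and $a_0$, whenever
$\beta(\G_n)\le\beta_0$ and $\gamma V^{1/3}\to\infty$. If $\beta(\G_n)\to0$, then
\eqref{gap} is automatic, and \eqref{limit} holds with $\xi_n=\zeta_n=1$ for
some sequence $p_n^*$.
\end{cor}

By \cite[Proposition 1.2]{II}, and since $\beta(\G)\le\gamma^{-3}\Omega^{-1}$,
the corollary applies to:
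\begin{itemize}
\item all Hamming graphs, including the hypercube, however $V$ tends to infinity;
\item nearest-neighbor tori of large dimension, fixed or growing, and
sufficiently spread-out tori of fixed dimension greater than six;
\item all transitive graphs with $\gamma^3\Omega\ge\beta_0^{-1}$ and
$\gamma V^{1/3}\to\infty$, with no condition on the girth.
\end{itemize}
Hypothesis \eqref{gap} has the right order.

\begin{prop}\label{sharp}
For all sufficiently small $a_0>0$, there is a sequence of transitive graphs
obeying the triangle condition, for which $\gamma V^{1/3}$ has a positive finite
limit and the conclusion \eqref{limit} of Theorem~\ref{main} fails.
\end{prop}

\subsubsection{The infrared bound}

The random walk enters the proof of Theorem~\ref{main} only through the next
theorem. We write $\preceq$ for the order of quadratic forms, and reserve $\le$
for entrywise inequalities between matrices.

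\begin{theorem}[The infrared bound]\label{irb}
If \eqref{tc} holds at $p$ with $a_0\le a_1$, then $T_p$ is invertible and
\begin{equation}\label{ir}
\tfrac18\big(\chi(p)^{-1}I+I-D\big)\ \preceq\ T_p^{-1}\ \preceq\
2\big(\chi(p)^{-1}I+I-D\big).
\end{equation}
\end{theorem}

\subsection{Discussion}

\subsubsection{Earlier work}

Heydenreich and van der Hofstad \cite{HH} conjectured that Aldous's limit holds
on high-dimensional tori. Blanc-Renaudie, Broutin and Nachmias \cite{BBN} proved
it for the hypercube, and for transitive graphs of diverging degree obeying
non-backtracking walk conditions of the kind introduced in \cite{HN}.
Blanc-Renaudie and Nachmias \cite{BN} proved it for the torus of fixed high
dimension. Their proof uses estimates on $\Z^d$ and a multi-arm incipient
infinite cluster. The universality of the susceptibility profile is discussed in
\cite{LPS}.

For their own graphs, these papers prove things that we do not: \cite{BBN}
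obtains convergence of clusters as metric spaces, and \cite{BN} identifies
$p^*_n$, $\xi_n$ and $\zeta_n$ in terms of percolation on $\Z^d$.
Theorem~\ref{main} concerns sizes only, but it needs no geometric input.

On tori, \eqref{ir} is proved in \cite{II} from the random walk triangle
condition. The convergence proof there relies on commutativity, and more general
graphs are left as an open case \cite[Section 1.8.1]{II}.

\subsubsection{The role of the spectral gap}

For a function $u$ on the vertices,
$\langle u,Tu\rangle=\E\sum_j(\sum_{x\in C_j}u(x))^2$. By \eqref{ir}, the
supremum of this quantity over mean-zero $u$ with $\|u\|^2=V$ is of order
$V\min\{\chi,\gamma^{-1}\}$. Under the triangle condition, \eqref{gap} is
therefore \emph{equivalent} to the statement that this supremum is $o(V^{4/3})$
at $p_c$, that is, to equidistribution of the large critical clusters. We do not
prove that \eqref{gap} is necessary for \eqref{limit} on every sequence of
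graphs. Proposition~\ref{sharp} shows this by example only.

\subsubsection{The method}

We stop the percolation process just below the window and compare the later
merging of its clusters with a multiplicative coalescent. This strategy comes
from \cite{BBSW,BBN,BN}. The idea that a dominant eigenvalue should drive the
matrix of merging rates towards rank one is from \cite{BN}. Our way of
implementing it is different. An exploration argument bounds \emph{every} rate
between large clusters by $1+O(a_0)$ times its mean-field value. The growth of
the susceptibility then forces a spectral gap for the rate matrix, and a second
exploration shows that later clusters see only its top eigenvector. No rate of
convergence in \eqref{gap} is needed.

For Theorem~\ref{irb} we use the Hara--Slade expansion \cite{HS} and the
diagrams of \cite{II}, with a bootstrap in the style of \cite{II}. The two-point
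function was treated as an operator in \cite{Koz,Hut}. Inequality \eqref{young}
below is a case of the noncommutative Young inequality (see \cite{JLW}), for
which we include a short proof.

\subsection{Organization}

Section~\ref{s2} collects elementary consequences of the triangle condition.
Theorem~\ref{irb} is proved in Section~\ref{s3}. In Section~\ref{s4} we show
that the merging rates are multiplicative, and in Section~\ref{s5} we complete
the proof of Theorem~\ref{main}. Corollary~\ref{rw} and Proposition~\ref{sharp}
are proved in Section~\ref{s6}. Throughout, $a_1$ is taken sufficiently small,
and $C$ is an absolute constant that may change from line to line.

\section{Consequences of the triangle condition}\label{s2}

We use the BK inequality and the tree-graph inequalities \cite{AN,Gri}. The
latter state that
\[
\Pb(x\conn y\conn z)\le\sum_w\tau(x,w)\tau(w,y)\tau(w,z),\qquad
\E|C(0)|^k\le C_k\chi^{2k-1}.
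\]
It is convenient to let each bond become occupied at rate $1/\Omega$, so that
$p=1-e^{-t/\Omega}$ at time $t$. We regard $T$ and $\chi$ as functions of either
$p$ or $t$. Distinct clusters $a,b$ merge at rate
\[
\Delta(a,b)=\sum_{x\in a,\,y\in b}D(x,y).
\]

\begin{lemma}\label{basic}
If \eqref{tc} holds at time $t$, then
\begin{equation}\label{di}
(1-a_0)\chi^2\le\frac{d\chi}{dt}\le\chi^2,\qquad p\le a_0,\qquad
1-\chi^{-1}\le p\Omega\le(1-a_0)^{-1}.
\end{equation}
If also $\chi\ge1/a_0$, then $(1-Ca_0)\chi^3\le\E|C(0)|^2\le\chi^3$.
\end{lemma}

\begin{proof}
Given vertices $z_1,\dots,z_k$, reveal their clusters in order. This can be done
with $k$ independent configurations, by restricting the $j$th to the complement
of the clusters already found. A connection $z_j\conn x_j$ in the $j$th
configuration survives the restriction unless there are $w$ and $i<j$ such that
$\{z_j\conn w\}\circ\{w\conn x_j\}$ occurs, and $z_i\conn w$ in the $i$th
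configuration. By the BK and tree-graph inequalities,
\begin{equation}\label{avoid}
\chi^k\Big(1-\sum_{i<j}T^3(z_i,z_j)\Big)\le
\E\Big[\prod_i|C(z_i)|;\ \text{the clusters are distinct}\Big]\le\chi^k .
\end{equation}
Since $T^2\le T^3$, the same bounds hold with the factor $|C(z_1)|$ omitted and
$\chi^k$ replaced by $\chi^{k-1}$.

We have $d\chi/dt=\sum_vD(0,v)\E[|C(0)||C(v)|;\,C(0)\ne C(v)]$, so \eqref{avoid}
gives the differential inequalities. Integration gives
$p\Omega\le t\le(1-a_0)^{-1}$. Also $\chi\le\sum_{j\ge0}(p\Omega)^j$, and
$p\le T^3(x,y)\le a_0$ for adjacent $x,y$.

For the lower bound on $\E|C(0)|^2$, take a vertex $v$, neighbors $z_1,z_2,z_3$
of $v$, and a configuration in which these four vertices have distinct clusters
and $x_i\in C(z_i)$. Make the three bonds $\{v,z_i\}$ occupied. Then
$x_1,x_2,x_3$ are connected. We can recover $v$ as the only vertex that
separates them pairwise, and hence we can recover the $z_i$. Summing over the
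$x_i$ and using \eqref{avoid} gives
$\E|C(0)|^2\ge(p\Omega)^3\chi^3(1-6a_0-3\Omega^{-1})$. This suffices, since
$p\Omega\ge1-a_0$ and $\Omega^{-1}\le2p\le2a_0$. The upper bound is the
tree-graph inequality.
\end{proof}

Assume now the triangle condition. For $0<\eta\le\lambda$, define $t_\eta$ by
$\chi(t_\eta)=\eta V^{1/3}$. By \eqref{di}, for $\eta'<\eta\le\lambda$,
\begin{equation}\label{times}
\frac1{\eta'}-\frac1\eta\le V^{1/3}(t_\eta-t_{\eta'})\le
\frac1{1-a_0}\Big(\frac1{\eta'}-\frac1\eta\Big).
\end{equation}
We need two results of \cite{I}, valid for large $V$. By \cite[Theorem 1.4]{I},
\begin{equation}\label{chiup}
\chi(t_\lambda+sV^{-1/3})\le81(1+s^2)V^{1/3}\qquad(s\ge0).
\end{equation}
By \cite[Theorem 1.7]{I}, $1-\E(1-1/k)^{|C(0)|}\le\sqrt{12/k}$ for
$t\le t_\lambda$. Hence $\Pb(|C(0)|\ge k)\le6/\sqrt k$, and
\begin{equation}\label{small}
\E\big[|C(0)|;\,|C(0)|<k\big]\le12\sqrt k\qquad(t\le t_\lambda).
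\end{equation}

Let $X(t)\in\ell^2_\downarrow$ be the sequence of cluster sizes at time $t$,
divided by $V^{2/3}$. Revealing one cluster at a time shows that the expectation
of $\sum\prod_i|a_i|^{k_i}$, over tuples of distinct clusters, is at most
$\prod_i\E\sum_a|a|^{k_i}$. With the tree-graph inequalities, and with
$m=\chi(t)V^{-1/3}$, this gives
\begin{equation}\label{mom}
\E\|X\|^2=m,\qquad \E\|X\|_k^k\le C_km^{2k-3},\qquad
\Var\big(\|X\|_k^k\big)\le C_km^{4k-3}\qquad(k\ge2).
\end{equation}
It also shows that every moment of $\|X\|$ is bounded when $m$ is bounded.

Finally, consider any graph whose vertices have masses $y_i$, and whose edges are
present independently with probabilities at most $d(i,j)$, where $d$ is
symmetric with operator norm $\|d\|<1$. Let $S$ be the sum of the squared
component masses. Summing over paths gives
\begin{equation}\label{paths}
\E S\le\sum_{j\ge0}\langle y,d^jy\rangle\le\frac{\|y\|^2}{1-\|d\|}.
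\end{equation}

\section{The infrared bound}\label{s3}

In this section we assume \eqref{tc} at some value of $p$, and therefore at all
smaller values. We set $\epsilon=a_0^{1/3}$.

\subsection{Invariant matrices}

Let $\Gamma$ be the automorphism group of $\G$. A matrix $B$ indexed by the
vertices is \emph{invariant} if $B(gx,gy)=B(x,y)$ for all $g\in\Gamma$. Let
$\tr=V^{-1}\Tr$. For matrices, $\|B\|_q=(\tr(B^*B)^{q/2})^{1/q}$ denotes the
normalized Schatten norm, and $\|B\|_\infty$ the operator norm. These norms
increase with $q$ and obey H\"older's inequality \cite{Sim}. The Hilbert--Schmidt
norm $\|B\|_\HS$ is not normalized.

For invariant $B$, let $\mass B=\sum_y|B(0,y)|$. This is also each absolute
column sum, so $\|B\|_\infty\le\mass B$. By the singular value decomposition, we
can write $B=FG$ with $FF^*=(BB^*)^{1/2}$ and $G^*G=(B^*B)^{1/2}$. These two
matrices are invariant, so all their diagonal entries equal $\|B\|_1$. Hence
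\begin{equation}\label{entry}
|B(x,y)|\le\|B\|_1 .
\end{equation}

The matrix $T=\E\sum_j1_{C_j}1_{C_j}^*$ is positive semidefinite, with
$\|T\|_\infty=\chi$, $\tr T=1$ and $\tr T^3\le1+a_0$. Let $J=p\Omega D$ and
$\tilde T=JT$. Since $|x-1|^3\le x^3-3x+2$ for $x\ge0$, and since
$\|J\|_3^3\le p\Omega\tr J^2=(p\Omega)^2p$, \eqref{di} gives
\begin{equation}\label{norms}
\|T\|_3\le2,\qquad\|T-I\|_3\le\epsilon,\qquad
\|\tilde T\|_3\le\|J\|_3+\|J\|_\infty\|T-I\|_3\le C\epsilon .
\end{equation}

\begin{lemma}\label{tet}
For real invariant matrices $X_1,X_2,X_3$,
\[
\Big|\frac1V\sum_{a,u,s,t}X_1(u,s)X_2(s,t)X_3(t,u)\,
\tau(a,u)\tau(a,s)\tau(a,t)\Big|\le\|T\|_3^3\prod_{i=1}^3\|X_i\|_{3/2}.
\]
\end{lemma}

\begin{proof}
We first show that real, invariant, positive semidefinite $H,H',H''$ obey
\begin{equation}\label{young}
\frac1V\sum_{x,y}H(x,y)H'(x,y)H''(x,y)\le\|H\|_{3/2}\|H'\|_{3/2}\|H''\|_{3/2}.
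\end{equation}
Write $H=\sum_ih_iE_i$, $H'=\sum_jh'_jE'_j$ and $H''=\sum_kh_k''E_k''$ in terms
of spectral projections, which are invariant. The numbers
$w_{ijk}=V^{-1}\sum_{x,y}E_i(x,y)E'_j(x,y)E''_k(x,y)$ are nonnegative by the
Schur product theorem. Also $\sum_kw_{ijk}=\tr E_i\,\tr E'_j$, and similarly for
the other two indices. Thus $w$ is a probability measure under which $h,h',h''$
are pairwise independent, and the left side of \eqref{young} is the mean of
$hh'h''=(hh')^{1/2}(h'h'')^{1/2}(h''h)^{1/2}$. H\"older's inequality with
exponents $3,3,3$ gives \eqref{young}.

Let $M$ be the diagonal matrix with entries $\tau(0,\cdot)$. The normalized sum
in the lemma equals $\Tr(X_1MX_2MX_3M)$. Write $X_i=F_iG_i$ as above. The trace
is bounded in absolute value by $\prod_i\|G_iMF_{i+1}\|_\HS$, with indices taken
cyclically. For $H=G_i^*G_i$ and $H'=F_{i+1}F_{i+1}^*$, invariance gives
\[
\|G_iMF_{i+1}\|_\HS^2=\sum_{x,y}H(x,y)H'(x,y)\tau(0,x)\tau(0,y)
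=\frac1V\sum_{x,y}H(x,y)H'(x,y)T^2(x,y).
\]
By \eqref{young}, this is at most $\|X_i\|_{3/2}\|X_{i+1}\|_{3/2}\|T\|_3^2$.
\end{proof}

\subsection{The lace expansion}

We quote the expansion and its diagrams from \cite[Sections 3.2 and 4.1]{II},
where they are derived on an arbitrary finite graph. There are nonnegative
invariant matrices $\Pi^{(N)}$ such that, for $M\ge1$ and
$\Pi_M=\sum_{N=0}^M(-1)^N\Pi^{(N)}$,
\begin{equation}\label{lace}
T=(I+\Pi_M)(I+JT)+R_M,\qquad |R_M(x,y)|\le(\Pi^{(M)}JT)(x,y).
\end{equation}
They obey $\Pi^{(0)}(x,y)\le\tau(x,y)^2-\delta_{x,y}$ and, for $N\ge1$,
\begin{multline}\label{diag}
\Pi^{(N)}(x,y)\le\sum A_3(x,s_1,t_1)
\prod_{i=1}^{N-1}\big[B_1(s_i,t_i,u_i,v_i)B_2(u_i,v_i,s_{i+1},t_{i+1})\big]\\
\times B_1(s_N,t_N,u_N,v_N)A_3(u_N,v_N,y).
\end{multline}
The sum is over all vertices $s_i,t_i,u_i,v_i$, and
\begin{align*}
A_3(s,u,v)&=\tau(s,u)\tau(s,v)\tau(u,v),\qquad
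B_1(s,t,u,v)=\tau(s,u)\tilde T(t,v),\\
B_2(u,v,s,t)&=\tau(u,v)\tau(u,t)\tau(v,s)\tau(s,t)
+\delta_{v,s}\,\tau(u,t)\sum_a\tau(a,s)\tau(a,u)\tau(a,t).
\end{align*}

Sum \eqref{diag} over $x$ and $y$, and cut the diagram at a factor
$B_1(s,t,u,v)$. Let $\Psi_i(s,t)$ be the part to its left, and $\bar\Psi_j(u,v)$
the part to its right, where $i$ and $j$ count the factors $B_1$ in these parts.
These are invariant matrices. We have $\Psi_0=\bar\Psi_0=T\circ T^2\le2T$, where
$\circ$ now denotes the entrywise product, and $\mass{\Psi_0}=\tr T^3\le2$.
Attaching the factor $B_1$ to either part gives
\begin{equation}\label{XY}
L_i=T\Psi_i\tilde T,\qquad \bar L_j=T\bar\Psi_j\tilde T^*,\qquad
\|L_i\|_{3/2}\le C\epsilon\mass{\Psi_i},\qquad
\|\bar L_j\|_{3/2}\le C\epsilon\mass{\bar\Psi_j},
\end{equation}
by \eqref{norms}. Moreover,
\[
\sum_{s,t}B_2(u,v,s,t)\le(2T+\Psi_0T)(u,v),\qquad
\sum_{u,v}B_2(u,v,s,t)\le(2T+T\Psi_0)(s,t),
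\]
and both matrices on the right have $\|\cdot\|_3$ norm at most $8$. By H\"older's
inequality, $\mass{\Psi_{i+1}}\le8\|L_i\|_{3/2}$ and
$\mass{\bar\Psi_{j+1}}\le8\|\bar L_j\|_{3/2}$. Therefore
\begin{equation}\label{Psi}
\mass{\Psi_i},\ \mass{\bar\Psi_i}\le2(C\epsilon)^i,\qquad
\mass{\Pi^{(N)}}\le2\|L_{N-1}\|_{3/2}\|T\|_3\le(C\epsilon)^N\quad(N\ge1).
\end{equation}
Also $\mass{\Pi^{(0)}}\le a_0$. We can thus let $M\to\infty$ in \eqref{lace}, to
get $T=(I+\Pi)(I+JT)$ with $\mass\Pi\le C\epsilon$. It follows that $T$ is
invertible and
\begin{equation}\label{inv}
T^{-1}=I-Q,\qquad Q=J+\Phi,\qquad\Phi=\sum_{j\ge1}(-1)^{j-1}\Pi^j .
\end{equation}
The matrix $Q$ is symmetric, with row sums $1-\chi^{-1}$. Hence
\begin{equation}\label{form}
\langle g,T^{-1}g\rangle=\chi^{-1}\|g\|^2+\tfrac12\sum_{x,y}Q(x,y)(g(x)-g(y))^2 .
\end{equation}

\subsection{The bootstrap argument}

A nonconstant real function $u$ on the vertices defines an invariant
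pseudometric $\rho$ by
\[
\rho(x,y)^2=\frac1{|\Gamma|}\sum_{g\in\Gamma}(u(gx)-u(gy))^2 .
\]
Let $B_\rho(x,y)=\rho(x,y)^2B(x,y)$. For invariant $B$,
\[
\mass{B_\rho}=\frac1V\sum_{x,y}|B(x,y)|(u(x)-u(y))^2 .
\]
We define
\[
f(p)=\max_u\ \mass{\Phi_\rho}/\mass{D_\rho}.
\]
The maximum can be taken over unit vectors of mean zero, on which the denominator
is bounded below. Since $\Phi=I-J-T^{-1}$, the function $f$ is continuous, and
$f(0)=0$.

Suppose that $f(p)\le\frac14$. Then, by \eqref{di},
\begin{equation}\label{Qform}
\tfrac12\sum_{x,y}|Q(x,y)|(g(x)-g(y))^2\le2\langle g,(I-D)g\rangle
\qquad\text{for all }g .
\end{equation}
With \eqref{form}, this gives the upper bound in \eqref{ir}. If
$p\Omega\ge\frac12$, then \eqref{form} gives
$T^{-1}\succeq\chi^{-1}I+\frac14(I-D)$. If $p\Omega<\frac12$, then $\chi\le2$,
and we use $T^{-1}\succeq\chi^{-1}I$ and $I-D\preceq2I$. In both cases the lower
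bound in \eqref{ir} holds. By continuity, Theorem~\ref{irb} therefore follows
from the next proposition, once $a_1$ is so small that $C\epsilon\le\frac18$.

\begin{prop}\label{boot}
If $f(p)\le\frac14$, then $f(p)\le C\epsilon$.
\end{prop}

For the proof, fix $u$ and normalize it so that $\mass{D_\rho}=1$. Then
$\mass{J_\rho}\le2$ and $\mass{Q_\rho}\le2$. We first bound a single weighted
line.

\begin{lemma}\label{line}
If $f(p)\le\frac14$, then $\|T_\rho\|_{3/2}\le C$.
\end{lemma}

\begin{proof}
For $j\in\Gamma$, let $U_j$ be the diagonal matrix with entries
$U_j(x)=|\Gamma|^{-1/2}u(jx)$, and let $N_j$ be the commutator $[U_j,Q]$. Then
$T_\rho=\sum_j[U_j,[U_j,T]]$. By \eqref{inv}, $[U_j,T]=TN_jT$, so
\begin{equation}\label{comm}
T_\rho=TQ_\rho T+2\sum_jTN_jTN_jT .
\end{equation}
The first term has $\|\cdot\|_{3/2}$ norm at most $2\|T\|_3^2$.

For the second term, define operators from functions of one vertex to functions
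of two vertices by
\begin{align*}
(\partial g)(x,y)&=|Q(x,y)|^{1/2}(g(x)-g(y)),\\
(O_jg)(x,y)&=\operatorname{sgn}(Q(x,y))\,|Q(x,y)|^{1/2}(U_j(x)-U_j(y))\,g(y).
\end{align*}
Since $N_j$ is antisymmetric,
\[
\langle g',N_jg\rangle=\tfrac12\sum_{x,y}N_j(x,y)
\big[(g'(x)-g'(y))g(y)-g'(y)(g(x)-g(y))\big].
\]
That is, $N_j=\frac12(\partial^*O_j-O_j^*\partial)$. We have
$\sum_jO_j^*O_j=\mass{Q_\rho}I$, and the Cauchy--Schwarz inequality in the
variable $x$ gives $\sum_jO_jO_j^*\preceq\mass{Q_\rho}I$. We have already seen
that $f(p)\le\frac14$ implies \eqref{ir}. With \eqref{Qform}, this gives
$\partial^*\partial\preceq32T^{-1}$. Hence $W=\partial T^{1/2}$ has operator norm
at most $\sqrt{32}$. With $Y_j=\frac12W^*O_j$, we obtain
\[
N_j=T^{-1/2}Y_j-Y_j^*T^{-1/2},\qquad
\sum_jY_j^*Y_j\preceq16I,\qquad\sum_jY_jY_j^*\preceq16I .
\]

The sum in \eqref{comm} is therefore a sum of four terms of the form
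$\pm T^{c_1}\Lambda(T^{c_2})T^{c_3}$, with $c_i\ge0$ and $c_1+c_2+c_3=2$. Here
$\Lambda(B)=\sum_jY'_jBY''_j$, and each of the families $(Y'_j)$, $(Y''_j)$ is
either $(Y_j)$ or $(Y_j^*)$. The map $\Lambda$ has norm at most $16$ for
$\|\cdot\|_\infty$. Its adjoint has the same form, so $\Lambda$ also has norm at
most $16$ for $\|\cdot\|_1$. By interpolation \cite[Chapter 2]{Sim}, the same is
true for every $\|\cdot\|_q$. H\"older's inequality with exponents $3/c_i$ then
bounds the $\|\cdot\|_{3/2}$ norm of each term by $16\|T\|_3^2$.
\end{proof}

\subsection{The diagrammatic bounds}

\begin{proof}[Proof of Proposition~\ref{boot}]
Since $T_\rho$ vanishes on the diagonal, Lemma~\ref{line} and \eqref{norms} give
\[
\mass{\Pi^{(0)}_\rho}\le\tr\big(T_\rho(T-I)\big)\le C\epsilon .
\]
For $N\ge1$, we follow the sequence $x,s_1,u_1,t_2,v_2,s_3,u_3,\dots,y$ through
the diagram \eqref{diag}. It has $2N+1$ steps. Each step is a line of the
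diagram, except that $v_i=s_{i+1}$ in the second term of $B_2$. Now
$\rho(x,y)^2$ is at most $2N+1$ times the sum of the squared lengths of the
steps. It remains to bound the diagram, summed over $x,y$ and divided by $V$,
with the weight $\rho^2$ on one of these lines. We use \eqref{XY}, \eqref{Psi}
and Lemma~\ref{line} in each case.

\smallskip\noindent\emph{Case (a): the weight is in $A_3$.}
By \eqref{entry}, the entries of $T_\rho T$ are at most $C$. So the weighted
$A_3$, summed over $x$ or $y$, is at most $CT$ entrywise. The diagram is at most
$C\|T\|_3$ times $\|\bar L_{N-1}\|_{3/2}$ or $\|L_{N-1}\|_{3/2}$, and hence at
most $(C\epsilon)^N$.

\smallskip\noindent\emph{Case (b): the weight is in the $i$th factor $B_1$.}
For odd $i$ it is on the line $\tau$, and the diagram equals
\[
\tr\big(\Psi_{i-1}^*T_\rho\bar\Psi_{N-i}\tilde T^*\big)\le
\mass{\Psi_{i-1}}\mass{\bar\Psi_{N-i}}\|T_\rho\|_{3/2}\|\tilde T\|_3
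\le(C\epsilon)^N .
\]
For even $i$ it is on the line $\tilde T$. We use the entrywise bound
$\tilde T_\rho\le2J_\rho T+2JT_\rho$, whose right side has $\|\cdot\|_{3/2}$ norm
at most $C$. The same argument then gives $(C\epsilon)^{N-1}$. This case occurs
only for $N\ge2$.

\smallskip\noindent\emph{Case (c): the weight is in the first term of the $i$th
factor $B_2$.}
Let $L=L_{i-1}$ and $\bar L=\bar L_{N-i-1}$. The diagram is the normalized trace
of a product of $L\circ T$, $T_\rho$, $\bar L\circ T$ and $T$, up to transposes
and order. Since $\mass{L\circ T}=\tr(LT)\le2\|L\|_{3/2}$, and similarly for
$\bar L$, it is at most
\[
4\|L\|_{3/2}\|\bar L\|_{3/2}\|T_\rho\|_{3/2}\|T\|_3\le(C\epsilon)^N .
\]

\noindent\emph{Case (d): the weight is in the second term of the $i$th factor
$B_2$.}
The diagram equals
\[
\frac1V\sum_{a,u,s,t}L(u,s)\bar L(s,t)T_\rho(t,u)\,\tau(a,u)\tau(a,s)\tau(a,t),
\]
which is at most $(C\epsilon)^N$ by Lemma~\ref{tet}.

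\smallskip
Altogether $\mass{\Pi^{(N)}_\rho}\le2(2N+1)^2(C\epsilon)^{\max\{N-1,1\}}$, so
$\mass{\Pi_\rho}\le C\epsilon$. By the triangle inequality for $\rho$,
$\mass{(\Pi^j)_\rho}\le j^2\mass{\Pi_\rho}\mass\Pi^{j-1}$. Hence
$\mass{\Phi_\rho}\le C\epsilon$, by \eqref{inv}.
\end{proof}

\section{The merging rates}\label{s4}

In this section and the next we assume the hypotheses of Theorem~\ref{main}. Let
$K=1+2a_0$. From now on, $\|B\|$ denotes the operator norm of a matrix $B$.

\subsection{An upper bound}

The following proposition is the only place where \eqref{gap} is used.

\begin{prop}\label{upper}
Fix $\eta\in(0,\lambda]$ and $c>0$. With probability tending to one, all pairs of
distinct clusters $a,b$ at time $t_\eta$ with $|a|,|b|\ge cV^{2/3}$ obey
$\Delta(a,b)\le K|a||b|/V$.
\end{prop}

\begin{proof}
Let $K_0=(1-a_0)^{-1}<K$. By Markov's inequality, it suffices to prove that
\begin{equation}\label{Xi}
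\Xi=\E\sum_{a\ne b}|a||b|\Big(\Delta(a,b)-K_0\frac{|a||b|}V\Big)_+^2=o(V^2).
\end{equation}
Fix $\eta'<\eta$. Let $T,\chi$ refer to time $t=t_\eta$, and let $T_1,\chi_1$
refer to time $t_1=t_{\eta'}$. Put $\theta=t-t_1$, so that $\theta\chi_1\le K_0$
by \eqref{times}. Let $T_1^\perp$ be the part of $T_1$ orthogonal to the
constants. By Theorem~\ref{irb} and \eqref{gap},
\begin{equation}\label{perp}
\|T_1^\perp\|\le8\gamma^{-1}=o(V^{1/3}).
\end{equation}
For a function $g$ and a vertex set $a$, write $g(a)=\sum_{z\in a}g(z)$.

Condition on the event that a given set $b$ is a cluster at time $t$. The bonds
that do not touch $b$ then have their original law. Let $g=D1_b$ and $h=T_1g$, so
that $\Delta(a,b)=g(a)$. For $x\notin b$, we explore the cluster $a$ of $x$ at
time $t$, as follows. First reveal the cluster of $x$ at time $t_1$. At each
later step, choose an unexamined bond from a discovered vertex to an undiscovered
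vertex $y\notin b$. This bond is vacant at time $t_1$. Reveal whether it is
occupied at time $t$, which has conditional probability at most $\theta/\Omega$.
If it is, reveal the cluster of $y$ at time $t_1$ among the undiscovered
vertices.

The cluster revealed from $y$ is stochastically dominated by an unconditioned
cluster. Its $g$-mass thus has conditional mean at most $h(y)$ and, by the
tree-graph inequality, conditional second moment at most $(T_1h^2)(y)$.
Subtracting the conditional mean of each increment after the first gives
\[
\Delta(a,b)\le I_x+M_x+\theta\,(Dh)(a),
\]
where $I_x$ is the $g$-mass of the first cluster, $M_x$ is the final value of a
martingale, and
\[
\E I_x^2\le(T_1h^2)(x),\qquad \E M_x^2\le\theta\,\E\big[(DT_1h^2)(a)\big].
\]
For any $\varphi\ge0$, the cluster $a=C(x)$ obeys
\[
\sum_{x\notin b}\E\,\varphi(a)\le\chi\|\varphi\|_1,\qquad
\sum_{x\notin b}\E\,\varphi(a)^2\le\chi\langle\varphi,T^2\varphi\rangle
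\le\chi^3\|\varphi\|^2 .
\]
In particular, $\sum_{x\notin b}\E(I_x^2+M_x^2)\le C\chi\|h\|^2$. Since
$h=\chi_1|b|/V+T_1^\perp g$, we also have
$\theta(Dh)(a)\le K_0|a||b|/V+\theta\,|DT_1^\perp g|(a)$. Summing over $x$
produces the factor $|a|$ in \eqref{Xi}. Removing the conditioning, we get
\begin{equation}\label{Xi2}
\Xi\le C\chi\,\E\sum_b|b|\,\|T_1D1_b\|^2
+C\theta^2\chi^3\,\E\sum_b|b|\,\|T_1^\perp D1_b\|^2 .
\end{equation}

Let $F=\E\sum_b|b|1_b1_b^*$. By the tree-graph inequality, $0\le F\le\chi T^2$.
Each of the matrices $B=T,T_1,T_1^\perp$ obeys
$\|B^2\|_\HS^2\le\|B\|\Tr B^3\le2V\|B\|$, by the triangle condition. Hence
\[
\E\sum_b|b|\,\|BD1_b\|^2=\Tr(DB^2DF)\le\|B^2\|_\HS\,\chi\|T^2\|_\HS
\le2V\chi^{3/2}\|B\|^{1/2}.
\]
Insert this into \eqref{Xi2}. Since $\eta\le\lambda$,
\[
\frac\Xi{V^2}\le C\lambda^{5/2}(\eta')^{1/2}
+C\lambda^{9/2}(\eta')^{-2}\Big(\frac{\|T_1^\perp\|}{V^{1/3}}\Big)^{1/2}.
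\]
Let $n\to\infty$, using \eqref{perp}, and then let $\eta'\to0$. This proves
\eqref{Xi}.
\end{proof}

\subsection{Removing the small clusters}

We now fix a sequence $\delta=\delta_n\to0$, so slowly that $\delta V^{1/3}\to\infty$
and that the conclusion of Proposition~\ref{upper} holds with $\eta=\delta$ and
$c=\delta^6$. Let $\cK$ be the set of clusters at time $t_\delta$ with size at
least $\delta^6V^{2/3}$. For distinct $a,b\in\cK$, let
\[
x_a=V^{-2/3}|a|,\qquad r_{ab}=V^{-1/3}\Delta(a,b),\qquad r_{aa}=0 .
\]
For $t\ge t_\delta$, the \emph{reduced graph} has vertex set $\cK$, masses $x_a$,
and an edge $ab$ whenever some bond between $a$ and $b$ is occupied at time $t$.
Given the configuration at time $t_\delta$, its edges appear independently, at
rates $r_{ab}$ on the time scale $V^{1/3}t$. Let $Y(t)\in\ell^2_\downarrow$ list
its component masses.

\begin{lemma}\label{reduce}
For each $s_0\ge0$ there is a constant $C'=C'(s_0,\lambda)$ such that, for
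$t_\delta\le t\le t_\lambda+s_0V^{-1/3}$,
\[
\E\|X(t)-Y(t)\|^2\le\E\big(\|X(t)\|^2-\|Y(t)\|^2\big)\le C'\delta .
\]
\end{lemma}

\begin{proof}
The first inequality is (M2). The quantity $V^{4/3}(\|X(t)\|^2-\|Y(t)\|^2)$
counts the pairs $(v,w)$ that are connected at time $t$ but do not lie in one
component of the reduced graph. Join such a pair by a self-avoiding path in the
graph of all time-$t_\delta$ clusters. This path visits some cluster
$a\notin\cK$. Then $v$ either lies in $a$, or is connected off $a$ to the outer
end of a bond leaving $a$ that became occupied during $(t_\delta,t]$. The same is
true of $w$, and the two connections are bond-disjoint. Given that $a$ is a
cluster at time $t_\delta$, the BK inequality bounds the expected number of these
pairs by $|a|^2(1+(t-t_\delta)\chi(t))^2$. By \eqref{times} and \eqref{chiup},
$(t-t_\delta)\chi(t)=O(\delta^{-1})$. By \eqref{small},
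$\E\sum_{a\notin\cK}|a|^2\le12\delta^3V^{4/3}$.
\end{proof}

\subsection{The spectrum of the rate matrix}

Let $\sigma=\sum_{a\in\cK}x_a^2$ and $x_*=\max_{a\in\cK}x_a$.

\begin{lemma}\label{good}
With probability tending to one,
\begin{equation}\label{goodev}
r_{ab}\le Kx_ax_b\ \text{ for all }a,b,\qquad\sigma\le(1+a_0)\delta,\qquad
x_*\le\delta^{9/8},\qquad\|r\|\ge(1-2a_0)\delta .
\end{equation}
\end{lemma}

\begin{proof}
The first bound holds by the choice of $\delta$. The next two follow from
\eqref{mom}, since $\Var(\|X(t_\delta)\|^2)$ and $\E\|X(t_\delta)\|_4^4$ are both
$O(\delta^5)$. For the last, let $t=t_{\sqrt\delta}$ and
$\theta=V^{1/3}(t-t_\delta)\le[(1-a_0)\delta]^{-1}$. If $\|r\|<(1-2a_0)\delta$,
then $\theta\|r\|\le1-a_0$, and \eqref{paths} bounds the conditional mean of
$\|Y(t)\|^2$ by $\sigma/a_0$. On the other hand, $\E\sigma\le\delta$, while
$\|Y(t)\|^2/\sqrt\delta\to1$ in probability by \eqref{mom} and
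Lemma~\ref{reduce}. So the last bound fails with probability tending to zero.
\end{proof}

Assume \eqref{goodev}. Let $\kappa_{ab}=r_{ab}/(x_ax_b)\in[0,K]$, and let
$\pi_a=x_a^2/\sigma$. The operator $(\kappa h)(a)=\sum_c\kappa_{ac}\pi_ch(c)$ on
$L^2(\pi)$ is unitarily equivalent to $r/\sigma$. Its top eigenvalue is therefore
$\mu=\|r\|/\sigma\ge1-3a_0$. The squares of its eigenvalues sum to at most $K^2$,
so all the other eigenvalues have absolute value at most
\begin{equation}\label{qgap}
(K^2-\mu^2)^{1/2}\le(10a_0)^{1/2}\le\tfrac14 .
\end{equation}
Let $\psi\ge0$ be the top eigenfunction, normalized in $L^2(\pi)$, and let
$\bar\psi=\sum_a\pi_a\psi(a)\le1$. Then $\|\psi\|_\infty\le K/\mu\le2$ and
$\mu\le K\bar\psi^2$. We define
\begin{equation}\label{alpha}
\alpha=\mu/\bar\psi^2\in[1-3a_0,K],
\end{equation}
and set $\alpha=1$ when \eqref{goodev} fails. The random variable $\alpha$ is
determined by the configuration at time $t_\delta$.

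\subsection{The rates are multiplicative}

Fix $\eta\in(0,\lambda]$. We use $A,B$ for components of the reduced graph at
time $t_\eta$. They have masses $y_A=\sum_{a\in A}x_a$, and they merge at rates
$r(A,B)=\sum_{a\in A,b\in B}r_{ab}$.

\begin{prop}\label{mult}
As $n\to\infty$, in probability,
\[
\cE=\sum_{A\ne B}y_Ay_B\,\big|r(A,B)-\alpha y_Ay_B\big|\to0 .
\]
\end{prop}

\begin{proof}
Until the last step, we condition on a configuration at time $t_\delta$ that
obeys \eqref{goodev}. Let $\theta=V^{1/3}(t_\eta-t_\delta)$. By \eqref{times} and
\eqref{goodev}, $\theta\sigma\le2$ and $\theta x_*\le2\delta^{1/8}$. For a
function $\varphi$ on $\cK$, write $\varphi[A]=\sum_{a\in A}x_a\varphi(a)$.

\smallskip\noindent\emph{Step 1: components do not see functions orthogonal to
$\psi$.}
Condition also on the event that a given set $B$ is a component, or else take
$B=\varnothing$ with no conditioning. We claim that, if $\varphi\perp\psi$ in
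$L^2(\pi)$, then under this conditioning
\begin{equation}\label{lln}
\E\sum_{A\ne B}y_A\,\varphi[A]^2\le
C\delta^{1/4}\|\varphi\|_\infty^2\,\E(1+\|y\|)^5 .
\end{equation}
We may assume that $\|\varphi\|_\infty=1$. By \eqref{qgap}, the series
$h=\sum_{j\ge0}(\theta\sigma\kappa)^j\varphi$ converges, and has $L^2(\pi)$ norm
at most $2$. It solves $h=\varphi+\theta\sigma\kappa h$. Since $\kappa_{ac}\le K$,
this equation gives $\|h\|_\infty\le C$.

Explore the component $A$ of a root $o\notin B$. At each step, take an
unprocessed discovered vertex $a$ and reveal its edges to the undiscovered
vertices outside $B$. The resulting increment of $h[\cdot]$ has conditional mean
\[
\sum_{c\notin B\text{ undiscovered}}(1-e^{-\theta r_{ac}})\,x_ch(c).
\]
Compare this with $\sum_{c\in\cK}\theta r_{ac}x_ch(c)=x_a(\theta\sigma\kappa h)(a)$.
The missing vertices $c$ lie in $A\cup B$, and $|1-e^{-z}-z|\le z^2$ for
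$z\ge0$. So the difference is at most
\[
C\theta x_a\sum_{c\in A\cup B}x_c^2+C\theta^2x_a^2\sum_cx_c^3
\le C\delta^{1/8}x_a(y_A+y_B+1).
\]
The conditional variance of the increment is at most
$C\theta x_a\sum_cx_c^3\le Cx_*x_a$. Every $a\in A$ is processed exactly once, so
\[
\varphi[A]=h[A]-(\theta\sigma\kappa h)[A]=x_oh(o)+M_o+e_o ,
\]
where $M_o$ is the final value of a martingale, $\E M_o^2\le Cx_*\E y_A$, and
$|e_o|\le C\delta^{1/8}y_A(y_A+y_B+1)$. Square this identity, multiply by $x_o$,
and sum over $o\notin B$. The left side of \eqref{lln} is then at most
\[
Cx_*\sigma+Cx_*\E\|y\|^2+C\delta^{1/4}\,\E\big[\|y\|^3(1+\|y\|)^2\big],
\]
which proves the claim.

\smallskip\noindent\emph{Step 2: a mean square estimate.}
Let
\[
\varphi_0=1-\bar\psi\,\psi,\qquad
\varphi_B(a)=\sum_{b\in B}x_b\kappa_{ab}-\mu\,\psi(a)\psi[B].
\]
Both functions are orthogonal to $\psi$, with $\|\varphi_0\|_\infty\le2$ and
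$\|\varphi_B\|_\infty\le Cy_B$. For $A\ne B$, the definition \eqref{alpha} gives
\[
r(A,B)=\varphi_B[A]+\mu\,\psi[A]\psi[B]
=\varphi_B[A]+\alpha\,(y_A-\varphi_0[A])(y_B-\varphi_0[B]).
\]
Hence
\[
|r(A,B)-\alpha y_Ay_B|\le|\varphi_B[A]|+Cy_A|\varphi_0[B]|+Cy_B|\varphi_0[A]| .
\]
Apply \eqref{lln} to $\varphi_0$ with $B=\varnothing$, and to $\varphi_B$ for
each $B$. We now average over the configuration at time $t_\delta$. Since
$\|y\|\le\|X(t_\eta)\|$ has bounded moments of all orders, both
$\sum_Ay_A\varphi_0[A]^2$ and $\sum_{A\ne B}y_Ay_B\varphi_B[A]^2$ tend to zero in
probability. Therefore so does
\[
\cE_2=\sum_{A\ne B}y_Ay_B\big(r(A,B)-\alpha y_Ay_B\big)^2 .
\]

\smallskip\noindent\emph{Step 3: conclusion.}
Let $c>0$. By the Cauchy--Schwarz inequality, the pairs with $y_A,y_B\ge c$
contribute at most $\cE_2^{1/2}\|y\|^2/c$ to $\cE$. By \eqref{goodev}, the other
pairs contribute at most $2K\|y\|^2\sum_{A:\,y_A<c}y_A^2$. If $y_A<c$ and $A$
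lies in a percolation cluster of mass at least $2c$, then $y_A^2$ is at most
$y_A$ times the mass of the rest of that cluster. Thus, with $X=X(t_\eta)$,
\[
\sum_{A:\,y_A<c}y_A^2\le\sum_{j:\,X_j<2c}X_j^2+\big(\|X\|^2-\|y\|^2\big).
\]
The right side has mean at most $12\sqrt{2c}+o(1)$, by \eqref{small} and
Lemma~\ref{reduce}. Let $n\to\infty$ and then $c\to0$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s5}

\subsection{Comparison with the coalescent}

For a vertex-weighted graph $\cG$, let $S(\cG)$ be the sum of its squared
component masses.

\begin{lemma}\label{stable}
Let $y_A>0$ be finitely many masses, and let $r,r'$ be symmetric rates with
$0\le r_{AB},r'_{AB}\le2y_Ay_B$. Let $\cG^-\subset\cG^+$ be the random graphs
obtained after time $\theta$ with rates $\min\{r,r'\}$ and $\max\{r,r'\}$,
coupled so that $\cG^+$ arises from $\cG^-$ by adding independent edges at rates
$|r-r'|$. For all $\theta_0,M,c>0$ there is a $c'>0$, depending only on these
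three numbers, such that if $\theta\le\theta_0$ and
$\cE=\sum_{A\ne B}y_Ay_B|r_{AB}-r'_{AB}|\le c'$, then
\[
\Pb\big(S(\cG^-)\le M,\ S(\cG^+)-S(\cG^-)>c\big)\le c .
\]
\end{lemma}

\begin{proof}
For distinct components $U,U'$ of $\cG^-$, let
$d(U,U')=\theta\sum_{A\in U,B\in U'}|r_{AB}-r'_{AB}|$, and let $d(U,U)=0$. Since
$d(U,U')\le2\theta y_Uy_{U'}$,
\[
\|d\|^2\le\sum_{U\ne U'}d(U,U')^2
\le2\theta^2\sum_{A\ne B}|r_{AB}-r'_{AB}|\;y_{U(A)}\,y_{U(B)}\,1\{U(A)\ne U(B)\},
\]
where $U(A)$ is the component of $A$. Fix $A\ne B$, and condition on the graph
$\cG_0$ obtained by deleting these two vertices from $\cG^-$. If $U(A)\ne U(B)$,
then $y_{U(A)}$ equals $y_A$ plus the total mass of the components of $\cG_0$
adjacent to $A$. This sum has conditional mean at most
$y_A(1+2\theta S(\cG_0))$, and is conditionally independent of the corresponding
sum for $B$. Since $S(\cG_0)\le S(\cG^-)$,
\[
\E\big[\|d\|^2;\,S(\cG^-)\le M\big]\le2\theta^2(1+2\theta M)^2\cE .
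\]
When $\|d\|<1$, \eqref{paths} bounds the mean of $S(\cG^+)-S(\cG^-)$ given
$\cG^-$ by $S(\cG^-)\|d\|/(1-\|d\|)$. Two applications of Markov's inequality
finish the proof.
\end{proof}

Write $t(s)=t_\lambda+sV^{-1/3}$. Fix $\eta$ and $s_0$, and let $y=Y(t_\eta)$. For
$t\ge t_\eta$, let $W(t)$ be the multiplicative coalescent started from $y$ and
run for time $\alpha V^{1/3}(t-t_\eta)$. We couple the graph with rates
$\alpha y_Ay_B$, which generates $W$, with the reduced graph, which has rates
$r(A,B)$, so that at all times both lie between the graphs $\cG^\pm$ of
Lemma~\ref{stable}.

For $t_\eta\le t\le t(s_0)$, the elapsed time $V^{1/3}(t-t_\eta)$ is bounded.
Also $S(\cG^-)\le\|X(t)\|^2$, whose mean is bounded by \eqref{chiup}. It follows
from Proposition~\ref{mult}, Lemmas~\ref{stable} and \ref{reduce}, and (M2) that
\begin{equation}\label{close}
\sup_{t_\eta\le t\le t(s_0)}\Pb\big(\|X(t)-W(t)\|>\eta^2\big)\to0 .
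\end{equation}
Since this is true for all fixed $\eta$ and $s_0$, it remains true with
$\eta=\eta_n\to0$ and $s_0=s_{0,n}\to\infty$ sufficiently slowly. We fix such
sequences, with $\eta_n>\delta_n$.

\subsection{Identification of the limit}

Define $\xi=\xi_n$ by $\xi^3=\E|C(0)|^2/\chi^3$, evaluated at time $t_\eta$. By
Lemma~\ref{basic}, $\xi=1+O(a_0)$. Then $\E\|X(t_\eta)\|_3^3=\xi^3\eta^3$. By
\eqref{mom}, and by \eqref{close} at $t=t_\eta$, we have in probability
\[
\|y\|^2/\eta\to1,\qquad\|y\|_3^3/(\xi\eta)^3\to1,\qquad\|y\|_\infty/\eta\to0 .
\]
So the vector $\xi y$ obeys the first two conditions of (M1). The sequence
$\xi W(t(s))$ is the coalescent started from $\xi y$ and run for time
$q=\alpha\xi^{-2}V^{1/3}(t(s)-t_\eta)$. We have $q-\|\xi y\|^{-2}=\Theta_n+B_ns$,
where
\[
B_n=\alpha\xi^{-2}=1+O(a_0),\qquad
\Theta_n=B_nV^{1/3}(t_\lambda-t_\eta)-\|\xi y\|^{-2}.
\]
The variables $\Theta_n$ and $B_n$ are determined by the configuration at time
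$t_\eta$. It remains to show that they are asymptotically deterministic.

Let $m_n(s)=\chi(t(s))V^{-1/3}$. For $s<0$, \eqref{di} gives
$(\lambda^{-1}+|s|)^{-1}\le m_n(s)\le2/|s|$. By \eqref{mom} and Chebyshev's
inequality,
\begin{equation}\label{conc}
\Pb\Big(\big|\,\|X(t(s))\|^2-m_n(s)\big|>m_n(s)^{9/4}\Big)\le Cm_n(s)^{1/2}.
\end{equation}
Take any subsequence along which $(\Theta_n,B_n)$ converges in law to some
$(\Theta,B)$, with $\Theta\in[-\infty,\infty]$. Pass to a further subsequence so
that $\xi_n^2m_n(s)\to m(s)$ for every negative integer $s$. By Skorokhod
representation, we can apply (M1) conditionally on the initial data.

The norm of the coalescent increases with time. So if $\Pb(\Theta=\infty)>0$,
then (M1) and $Z_1(s)\to\infty$ show that $\|W(t(0))\|$ is not tight. This
contradicts \eqref{close} and \eqref{mom}. If $\Pb(\Theta=-\infty)=c>0$, then
(M1), (M3) and \eqref{close} show that, for each fixed $s$ and $c'>0$,
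$\liminf_n\Pb(\|X(t(s))\|<c')\ge c$. This contradicts \eqref{conc} when $s$ is
sufficiently negative. Hence $\Theta$ is finite, and
\begin{equation}\label{mix}
\xi_nX(t(s))\Rightarrow Z(\Theta+Bs),
\end{equation}
with $Z$ independent of $(\Theta,B)$.

Now let $s\to-\infty$ through the integers. By \eqref{conc} and \eqref{mix},
$\|Z(\Theta+Bs)\|^{-2}-m(s)^{-1}\to0$ in probability. With (M3), this gives
\[
\Theta+Bs+m(s)^{-1}\to0\qquad\text{in probability.}
\]
If $(\Theta',B')$ is an independent copy of $(\Theta,B)$, it follows that
$(\Theta-\Theta')+(B-B')s\to0$ in probability. Therefore $B=B'$ and
$\Theta=\Theta'$ almost surely, and $(\Theta,B)$ is constant.

We have shown that every subsequential limit of $(\Theta_n,B_n)$ is a finite
constant. Let $\bar\Theta_n$ and $\bar B_n$ be medians of $\Theta_n$ and $B_n$.
Then $\bar\Theta_n$ is bounded, and $\Theta_n-\bar\Theta_n$ and $B_n-\bar B_n$
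tend to zero in probability. By (M1) and \eqref{close}, for any $s_n\to s$,
\[
\xi_nX\big(t\big((s_n-\bar\Theta_n)/\bar B_n\big)\big)\Rightarrow Z(s),
\]
jointly for finitely many such sequences. Since $dp/dt=(1-p)/\Omega$ and
$p_c\le a_0$, this proves \eqref{limit}, with $p_n^*$ the density at time
$t(-\bar\Theta_n/\bar B_n)$ and with $\zeta_n=(1-p_c)/\bar B_n$. Finally,
$\|X\|^2$ is uniformly integrable in the window, by \eqref{mom} and
\eqref{chiup}. This gives the convergence of the susceptibility, and completes
the proof of Theorem~\ref{main}. \qed

\section{Random walk conditions and sharpness}\label{s6}

\begin{proof}[Proof of Corollary~\ref{rw}]
Let $a(p)=\max_{x,y}(T_p^3(x,y)-\delta_{x,y})$. This is continuous in $p$, and
$a(0)=0$. Suppose that $p\le p_c$ and $a(p)\le a_1$. By Theorem~\ref{irb},
$T\preceq R$, where $R=8(\chi^{-1}I+I-D)^{-1}$ commutes with $J$. By the
monotonicity of eigenvalues,
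\[
\|JT^{1/2}\|_6^6=\tr(JTJ)^3\le\tr(JRJ)^3\le C(\lambda^3+\beta(\G)),
\]
where $\lambda^3$ accounts for the constant eigenfunction. Hence
$\|\tilde T\|_3\le\|JT^{1/2}\|_6\|T^{1/2}\|_6\le C(\lambda^3+\beta(\G))^{1/6}$.
The BK inequality gives $T\le I+\tilde T$, and therefore
$T^3\le I+3\tilde TT^2$. By \eqref{entry},
\[
a(p)\le3\|\tilde T\|_3\|T\|_3^2\le C(\lambda^3+\beta(\G))^{1/6}.
\]
If $\lambda$ and $\beta_0$ are so small that the right side is less than $a_1$,
then by continuity this bound holds for all $p\le p_c$. This proves the first
assertion.

If $\beta(\G_n)\to0$, then $(1-\gamma)^2\gamma^{-3}\le\beta(\G_n)V$ implies
\eqref{gap}. Moreover, for each $a_0>0$, the triangle condition holds for some
$\lambda>0$ and all large $n$. Theorem~\ref{main} and a diagonal argument give
\eqref{limit}, locally uniformly in $s$, with $\xi_n,\zeta_n\to1$. These
constants can then be replaced by $1$.
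\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}]
Fix $c>0$, and let $k=\lceil cm^{2/3}\rceil$. On the vertex set
$\Z_m\times\{0,1\}$, make each layer a complete graph, and join $(x,0)$ to
$(y,1)$ when $y-x\in\{1,\dots,k\}$. Translations and the map
$(x,i)\mapsto(-x,1-i)$ show that the graph is transitive. It has $V=2m$ and
$\Omega=m-1+k$. For large $m$ its gap is $\gamma=2k/\Omega$, so
$\gamma V^{1/3}\to2^{4/3}c$.

Comparison with one layer shows that $p_c\le2/m$ for large $m$. For $x\ne y$ and
$p\le p_c$, we have $\tau(x,y)\le p\chi\le4\chi/V$. Hence
$T^3(x,y)\le\delta_{x,y}+64\lambda^3+o(1)$, and the triangle condition holds for
small $\lambda$, independent of $c$.

Let $p_s=(1+sm^{-1/3})/m$, and let $\chi_0=O_s(m^{1/3})$ be the susceptibility of
one layer at $p_s$. Splitting a path at the bonds between the layers gives
$\chi_0\le\chi(p_s)\le\chi_0/(1-pk\chi_0)$, provided that $pk\chi_0<1$. Here
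$pk\chi_0=O_s(c)$. In particular, for small $c$, $p_c$ lies in the scaling window
of one layer. By (M2), deleting the bonds between the layers changes the
rescaled cluster sizes at $p_s$ by $O_s(c)$ in mean square. After this deletion,
the sizes divided by $m^{2/3}$ converge to the decreasing rearrangement $Z'(s)$
of two independent copies of $Z(s)$, by \cite{Ald}.

Suppose that \eqref{limit} held for a sequence of values $c\to0$. Take
subsequential limits, first in $m$ and then in $c$. We find that $Z'(s)$ has the
law of $b_1Z(b_2s+b_3)$ for all $s$, where $b_1,b_2\in(0,\infty)$. The shift
$b_3$ is finite, because $Z'(s)$ is finite and nonzero. As $s\to\infty$, the
ratio of the second entry to the first tends to $1$ for $Z'(s)$, and to $0$ for
$Z(b_2s+b_3)$. This is a contradiction, so \eqref{limit} fails for all
sufficiently small $c$.
\end{proof}

\end{document}
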